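\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kn}{\mathsf{k}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Propagation of chaos and the Euler equations]{Propagation of chaos and the Euler equations for a dilute Newtonian gas with vanishing noise}
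\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the compressible Euler equations from Newtonian particles that interact through a repulsive potential of finite range and are subject to a white noise and a drag, both of vanishing intensity on the macroscopic scale. The number of particles may be sent to infinity first, at fixed volume fraction, and the volume fraction to zero afterwards. With the white noise alone, we obtain the incompressible Euler equations. The main step is to show that a bound on the Fisher information of the $N$-particle law, of the kind used by Fournier and Mischler for Kac's model, forces molecular chaos both before and after each collision, and hence local equilibrium.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Euler equations}
Let $\T=\R^3/\mathbb{Z}^3$. For $\rho\geq0$, $u\in\R^3$ and $\theta>0$, the Maxwellian with these parameters is
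$$
M_{\rho,u,\theta}(v)=\rho\,(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}.
$$
We speak of a local Maxwellian when the parameters depend on $x\in\T$, and we set $M_*=M_{1,0,1}$. For $\lambda\geq0$, and with $e=\frac12|u|^2+\frac32\theta$, consider the system
\begin{equation}\label{euler}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla(\rho\theta)&=-\lambda\rho(|u|^2+5\theta)u,\\
\partial_t(\rho e)+\dv(\rho(e+\theta)u)&=\lambda\rho(3-|u|^4-10\theta|u|^2-15\theta^2).
\end{aligned}
\end{equation}
When $\lambda=0$, these are the compressible Euler equations of a monatomic ideal gas. In terms of $M=M_{\rho,u,\theta}$, system \eqref{euler} reads
\begin{equation}\label{moments}
\int_{\R^3}(1,v,|v|^2)\big[\partial_tM+v\cdot\nabla_xM-\lambda\Delta_vM-\lambda\dv_v(|v|^2vM)\big]\dd v=0.
\end{equation}

A \emph{smooth solution} on $[0,T]$ is a $C^\infty$ solution with $\rho>0$, $\theta>0$ and $\int_\T\rho=1$. The system is symmetrizable hyperbolic, and we use the following standard consequence, see \cite{Kato} or \cite[Chapter 2]{Majda}. Given a smooth solution on $[0,T]$ for $\lambda=0$, there is for each small $\lambda>0$ a smooth solution on $[0,T]$ with the same initial datum, and the two differ by $O(\lambda)$ in the uniform norm. We denote by $M_t$ and $M^\lambda_t$ the corresponding local Maxwellians.

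\subsection{The particle system}
We fix a smooth radial potential $\Phi:\R^3\setminus\{0\}\to\R_+$ such that
\begin{equation}\label{pot}
\begin{gathered}
\Phi(y)=0\ \text{ if }|y|\geq1,\qquad y\cdot\nabla\Phi(y)<0\ \text{ if }0<|y|<1,\\
\lim_{y\to0}\Phi(y)=\infty,\qquad |y||\nabla\Phi(y)|\leq C(1+\Phi(y)).
\end{gathered}
\end{equation}
Any inverse power law, smoothly truncated, is an example. We set $\Psi=\Phi+|y||\nabla\Phi|$. Given a range $\e>0$ and $N$ particles $Z^i=(X^i,V^i)\in\T\times\R^3$, we write
$$
U^i=\sum_{j\neq i}\Phi\Big(\frac{X^i-X^j}\e\Big),\qquad W^i=\sum_{j\neq i}\Psi\Big(\frac{X^i-X^j}\e\Big).
$$
The energy is $\cE=\frac12\sum_i(|V^i|^2+U^i)$. The particles evolve according to $\dd X^i_t=V^i_t\dd t$ and
\begin{equation}\label{sde}
\dd V^i_t=-\frac1\e\sum_{j\neq i}\nabla\Phi\Big(\frac{X^i_t-X^j_t}\e\Big)\dd t+\sqrt{2\lambda}\,\dd B^i_t-\kappa\lambda(|V^i_t|^2+W^i_t)V^i_t\,\dd t,
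\end{equation}
where the $B^i$ are independent Brownian motions, $\lambda>0$, and $\kappa\in\{0,1\}$ switches the drag off or on. The energy is a Lyapunov function, so \eqref{sde} has a unique global strong solution. We denote by $F^N_t$ its law at time $t$. We always assume that $F^N_0$ is symmetric, that it has finite entropy, and that $\cE$ has moments of all orders under $F^N_0$.

The volume fraction and the mean free path, or Knudsen number, are
$$
\phi=N\e^3\qquad\text{and}\qquad\kn=(N\e^2)^{-1}=\e/\phi .
$$
Throughout the paper, $\lambda$ is fixed and $\lim$, $\limsup$ and $o(1)$ refer to an arbitrary sequence of pairs $(N,\e)$ such that
\begin{equation}\label{regime}
\phi\to0\qquad\text{and}\qquad N\phi^{14}\to\infty .
\end{equation}
The second condition means that $\kn=o(\phi^4)$. The volume fraction may vanish arbitrarily slowly. In particular, every statement below holds for the iterated limit in which \emph{$N\to\infty$ at fixed $\phi$, and then $\phi\to0$}.

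Note how weak the perturbation is. During a macroscopic time of order one, a particle undergoes about $1/\kn\to\infty$ collisions, while the total kick it receives from the noise is of order $\sqrt\lambda$. Without the potential, this noise would not produce local equilibrium.

\subsection{Propagation of chaos}
For a symmetric law $F$ on $(\T\times\R^3)^N$ and a probability density $M$ on $\T\times\R^3$, we set
$$
H_N(F|M)=\frac1N\int F\log\frac F{M^{\otimes N}},\qquad I(F)=\int\frac{|\nabla_{v_1}F|^2}F .
$$
The $j$-th marginal of $F$ is at $L^1$ distance at most $(2jH_N(F|M))^{1/2}$ from $M^{\otimes j}$. Thus $H_N(F^N|M)\to0$ is a strong form of chaos. It also implies that the empirical density, momentum and energy fields converge to those of $M$.

To describe the gas on the scale of the mean free path, we pick $(\tm,\yy)$ uniformly in $[0,T]\times\T$, independently of the particles, and we introduce the local empirical measure
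\begin{equation}\label{pi}
\pi^N=\phi^2\sum_{i=1}^N\delta_{((X^i_\tm-\yy)/\kn,\;V^i_\tm)} .
\end{equation}
Since $\phi^2N\kn^3=1$, its mean mass per unit volume is $1$. We regard it as a random Radon measure on $\R^3\times\R^3$, with the vague topology.

\subsection{Main results}
The first result is the derivation of the compressible Euler equations.

\begin{thm}\label{th:comp}
Assume \eqref{pot} and let $\kappa=1$. Consider a smooth solution on $[0,T]$ of the Euler equations, that is of \eqref{euler} with $\lambda=0$. There are $\lambda_0>0$ and $C$ such that the following holds for all $\lambda\in(0,\lambda_0]$. If $H_N(F^N_0|M_0)+\E[U^1_0]\to0$ in the limit \eqref{regime}, then
$$
\lim\,\sup_{t\leq T}H_N(F^N_t|M^\lambda_t)=0\qquad\text{and}\qquad\limsup\,\sup_{t\leq T}H_N(F^N_t|M_t)\leq C\lambda^2 .
$$
\end{thm}

The assumption holds when $F^N_0$ is $M_0^{\otimes N}$ conditioned on all mutual distances being larger than $\e$, since this event has probability at least $(1-C\phi)^N$. The drag serves only to control the energy flux of very energetic particles. At low Mach number it is not needed.

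\begin{thm}\label{th:incomp}
Assume \eqref{pot} and let $\kappa=0$. Let $(w,P)$ be a smooth solution on $[0,T]\times\T$ of
$$
\partial_tw+w\cdot\nabla w+\nabla P=0,\qquad\dv w=0 .
$$
There are $\delta_0>0$ and $C$ such that the following holds for all $0<\lambda\leq\delta\leq\delta_0$. If $H_N(F^N_0|M_{1,\delta w_0,1})+\E[U^1_0]\to0$ in the limit \eqref{regime}, then
$$
\limsup\,\sup_{t\leq T}H_N\big(F^N_{t/\delta}\,\big|\,M_{1,\,\delta w_t,\,1+2\lambda t/\delta}\big)\leq C\delta^4 .
$$
\end{thm}

In particular, the empirical momentum field at time $t/\delta$, divided by $\delta$, is weakly within $O(\delta)$ of $w_t$. Both theorems rest on the next one. It holds for large data and for all times, including after shocks have formed.

\begin{thm}\label{th:loc}
Assume \eqref{pot}, and let $\kappa\in\{0,1\}$, $\lambda>0$ and $T>0$. Suppose that
\begin{equation}\label{init}
\limsup\big(H_N(F^N_0|M_*)+\E[U^1_0]\big)<\infty .
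\end{equation}
Then $\pi^N$ is tight in the limit \eqref{regime}. Any limit point a.s. has a density $f(x,v)$, and $f(x,\cdot)$ is a Maxwellian, possibly zero, for a.e. $x\in\R^3$.
\end{thm}

Kac \cite{Kac} proposed his stochastic model as a substitute for Newton's equations in which molecular chaos can be proved. For moderately soft potentials this was achieved by Fournier and Mischler \cite{FM}; see \cite{LXZ} for rates and \cite{Tab} for the Landau equation. Their proof rests on a bound, uniform in $N$, on the Fisher information of the $N$-particle law. They obtain it by extending the monotonicity theorems of \cite{GS,ISV}, and they exploit it as in \cite{FHM}. The present work started from the question of what such a bound implies when the collisions obey Newton's law.

There are two known routes from Newtonian particles to the Euler equations, see \cite{Spohn,PS}. The first one goes through the Boltzmann equation, derived for short times by Lanford \cite{Lanford}, see also \cite{GST,PSS}. Deng, Hani and Ma \cite{DHM1} reached long times for hard spheres, and potentials of finite range are treated in \cite{DJW,OA}. Fluid equations are deduced in \cite{DHM2}. These results need no noise. However, the number $1/\kn$ of collisions per particle is at most a power of $\log\log N$, so that $\phi$ is essentially $N^{-1/2}$.

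The second route, which goes back to Morrey \cite{Morrey}, keeps $\phi$ fixed. It meets two obstacles: the proof of local equilibrium, and large velocities. Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations, with the pressure law of the dense gas, after two changes in the dynamics. They add a conservative noise whose intensity tends to \emph{infinity} in macroscopic units, and it is this noise that creates local equilibrium, see also \cite{LO}. They also replace $|v|^2/2$ by a kinetic energy with bounded gradient.

To our knowledge, Theorems \ref{th:comp} and \ref{th:incomp} are the first derivations of the Euler equations in which $N$ tends to infinity at fixed volume fraction and local equilibrium is produced by the collisions. The Hamiltonian is the classical one, and the perturbation can be taken arbitrarily small in macroscopic units.

\begin{rk}
We do not treat $\lambda=0$, nor potentials of infinite range. We need $\phi\to0$ at the end, so that we only see the ideal gas law, and we obtain no rate in $\phi$. The noise is used only to bound $\int_0^TI(F^N_t)\dd t$. The proof of Theorem~\ref{th:loc} applies to the deterministic dynamics whenever this bound holds.
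\end{rk}

\subsection{Strategy of the proof}
As in \cite{GPV}, the entropy dissipation bounds the Fisher information on average in time. This says that the velocity of one particle may be slightly shifted, all the others being fixed, at a small cost in total variation. We then proceed in three stages.

First, a typical particle flies freely during a small fraction of the mean free time. We prove this by an induction over time scales that starts at the duration of a collision.

Second, a free flight turns a shift of the velocity into a shift of the position, as in H\"ormander's commutator $[\nabla_v,v\cdot\nabla_x]=\nabla_x$. Given all the other particles, the position of one particle is therefore smooth on the scale of the mean free path, which is much larger than $\e$.

Third, this smoothness lets us count both the pairs that are about to collide and the pairs that have just collided, as if the particles were independent. Each pair of the first kind becomes a pair of the second kind. This gives $f(v)f(v_*)\leq f(v')f(v'_*)$, which forces $f$ to be Maxwellian. That factorization on both sides of a collision is possible only at equilibrium is a classical observation, see \cite{BGSS}. We never derive the Boltzmann equation, and we use no expansion in collision trees.

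Theorems \ref{th:comp} and \ref{th:incomp} then follow from the relative entropy method of Yau \cite{Yau,OVY}.

\subsection{Plan of the paper}
Section \ref{sec:fisher} contains the bounds on the entropy and the Fisher information. Section \ref{sec:binary} recalls some facts about binary collisions. Free flights and shifts are studied in Section \ref{sec:free}. We prove Theorem \ref{th:loc} in Section \ref{sec:loc}, and Theorems \ref{th:comp} and \ref{th:incomp} in Section \ref{sec:euler}.

\section{The entropy and the Fisher information}\label{sec:fisher}

We often use the entropy inequality
\begin{equation}\label{entin}
\E_F[G]\leq NH_N(F|M)+\log\E_{M^{\otimes N}}[e^G].
\end{equation}
For $K\geq4$, we say that a particle is \emph{$K$-sparse} if every dyadic cube $Q\subset\T$ containing it contains at most $K(1+N|Q|)$ particles. A ball of radius $r$ contains at most $CK(1+Nr^3)$ particles that are $K$-sparse.

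\begin{lemma}\label{static}
(a) For any configuration,
$$
\sum_iW^i\leq C\sum_iU^i+C\,\#\{i:\min_{j\neq i}|X^i-X^j|\leq\e\}.
$$
(b) If $F$ is symmetric, $H_N(F|M_*)\leq A$ and $\phi$ is small, then
$$
\PP_F\big(\min_{j\neq1}|X^1-X^j|\leq2\e\big)\leq\frac{C_A}{|\log\phi|},\qquad\PP_F(\text{particle $1$ is not $K$-sparse})\leq\frac{C_A}{\log K}.
$$
\end{lemma}

\begin{proof}
By \eqref{pot}, $\Psi\leq C(\Phi+\one_{\{|y|<1\}})$. Cut $\T$ into equal cubes $c$ of side between $\e/10$ and $\e/4$. Let $n_c$ be the number of particles in $c$ that are within $\e$ of another particle. There are at most $C\sum_cn_c^2$ pairs at distance less than $\e$, and $n_c(n_c-1)\leq C\sum_{X^i\in c}U^i$. This proves (a).

For (b), suppose that $O_i\subset\T$ depends only on $X^1,\dots,X^{i-1}$ and has volume at most $q<1$. Call $i$ \emph{late} if $X^i\in O_i$, and let $L$ be the number of late particles. Under $M_*^{\otimes N}$ we have $\E[q^{-L}]\leq2^N$. Hence by \eqref{entin},
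$$
\E_F[L]\leq(A+\log2)N/\log(1/q).
$$
First let $O_i$ be the $2\e$-neighborhood of $\{X^1,\dots,X^{i-1}\}$, so that $q=C\phi$. Given the unlabelled configuration, a particle that is within $2\e$ of another one is late with probability at least $1/2$. This gives the first bound.

Next let $O_i$ be the union of the dyadic cubes $Q$ that contain at least $KN|Q|/2$ of the points $X^1,\dots,X^{i-1}$. The maximal such cubes are disjoint, so that we may take $q=2/K$. In a dyadic cube $Q$ with more than $K(1+N|Q|)$ particles, at least half of them are late. The maximal such cubes being disjoint, at most $2L$ particles fail to be $K$-sparse.
\end{proof}

\begin{prop}\label{apriori}
Set $S(F)=\frac1N\int F\log F$. For $0\leq s\leq t$,
\begin{equation}\label{diss}
S(F^N_t)+\lambda\int_s^tI(F^N_r)\dd r\leq S(F^N_s)+\kappa\lambda\int_s^t\E\big[5|V^1_r|^2+3W^1_r\big]\dd r .
\end{equation}
Under \eqref{init}, there is a constant $C$, which depends on $\lambda$ and $T$, such that for $N$ large,
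\begin{equation}\label{bounds}
\sup_{t\leq T}\Big(\E\big[|V^1_t|^2+W^1_t\big]+H_N(F^N_t|M_*)\Big)+\int_0^TI(F^N_t)\dd t\leq C .
\end{equation}
\end{prop}

\begin{proof}
By the It\^o formula, the drift of $\cE$ is at most $3\lambda N$, and all moments of $\cE$ are locally bounded in time.

Modify $\Phi$ on $\{\Phi>2n\}$ so that it becomes smooth, and multiply the drag by a smooth nonincreasing cutoff of $\cE/n$. The drift then has bounded derivatives, and \eqref{diss} is the classical entropy balance of a Fokker--Planck equation. Indeed, the Hamiltonian vector field is divergence free, $\dv_{v}((|v|^2+W)v)=5|v|^2+3W$, and the cutoff only decreases this divergence. The modified process coincides with the true one until the energy reaches the order $n$, and the moments of its energy are bounded uniformly in $n$. We let $n\to\infty$ and use the lower semicontinuity of the left-hand side.

By \eqref{init} and \eqref{entin}, $\E[|V^1_0|^2]\leq C$. Hence $\E[|V^1_t|^2+U^1_t]\leq C$ on $[0,T]$, and $\E[W^1_t]\leq C$ by Lemma \ref{static}(a). Since $H_N(F|M_*)=S(F)+\frac12\E_F[|V^1|^2]+\frac32\log(2\pi)$ is nonnegative, \eqref{bounds} follows from \eqref{diss}.
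\end{proof}

For nonnegative functions $m,M$ on $\R^3$, we set $h(m|M)=\int(m\log\frac mM-m+M)\dd v$. We write $\square=(0,1)^3$.

\begin{lemma}\label{lsc}
Assume \eqref{init}. Then $\pi^N$ is tight, and $\pi^N(Q\times\R^3)$ is uniformly integrable for each bounded $Q\subset\R^3$. Suppose that $(\tm,\yy,\pi^N)$ converges in law to $(\tm,\yy,\pi)$. Then $\pi$ a.s. has a density $f$, its law is invariant under translations in $x$, and
$$
\E\int_{\square\times\R^3}f=1,\qquad\E\int_{\square\times\R^3}|v|^2f<\infty .
$$
Moreover, for any smooth positive local Maxwellian $M_t(x,v)$ of total mass $1$,
\begin{equation}\label{eq:lsc}
\E\int_\square h\big(f(x,\cdot)\,|\,M_\tm(\yy,\cdot)\big)\dd x\leq\liminf\frac1T\int_0^TH_N(F^N_t|M_t)\dd t .
\end{equation}
\end{lemma}

\begin{proof}
Since $\yy$ is uniform, $\E[\pi^N(Q\times\R^3)]=|Q|$ and $\E\int_{Q\times\R^3}|v|^2\dd\pi^N\leq C|Q|$. This gives tightness, and translation invariance is clear. The $K$-sparse particles contribute at most $C_QK$ to $\pi^N(Q\times\R^3)$. The others contribute at most $C|Q|/\log K$ in mean, by Lemma~\ref{static}(b). This proves the uniform integrability, and the statements on the moments follow.

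Take $\psi_1=0$ and $\psi_2,\dots,\psi_m\in C_c(\square\times\R^3)$. Let $\pi^N_{t,y}$ be the measure \eqref{pi} for $(\tm,\yy)=(t,y)$, and set
$$
J(t,y)=\max_{l\leq m}\Big[\langle\pi^N_{t,y},\psi_l\rangle-\int(e^{\psi_l(x,v)}-1)M_t(y+\kn x,v)\dd x\dd v\Big]\geq0 .
$$
Consider $n=\lfloor1/\kn\rfloor^3$ disjoint cubes $y+y_a+\kn\square$. For any $\psi$, we have $\E_{M^{\otimes N}}\exp\sum_i\psi(Z^i)\leq\exp(N\int(e^\psi-1)M)$. Summing over the $m^n$ ways of choosing one function $\psi_l$ in each cube, and using $N\kn^3=\phi^{-2}$, we find that $\exp(\phi^{-2}\sum_aJ(t,y+y_a))$ has mean at most $m^n$ under $M_t^{\otimes N}$. We apply \eqref{entin} and average over $(t,y)$, which gives
$$
\E[J(\tm,\yy)]\leq\frac{1+o(1)}T\int_0^TH_N(F^N_t|M_t)\dd t+\phi^2\log m .
$$
We pass to the limit by Fatou's lemma, and then let the $\psi_l$ exhaust a countable dense family. By the variational formula for the entropy, the maximum increases to $\int_\square h(f|M_\tm(\yy))\dd x$ if $\pi$ has a density $f$ on $\square\times\R^3$, and to $\infty$ otherwise. The choice $M=M_*$ and \eqref{bounds} show that the density exists.
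\end{proof}

\section{Reminder about binary collisions}\label{sec:binary}

Consider two particles that interact through $\Phi$, with incoming velocities $v\neq v_*$ and impact vector $b\in(v-v_*)^\perp$, $|b|<1$. We denote by $(b',v',v'_*)$ the outgoing impact vector and velocities. The following facts are classical for repulsive potentials, see \cite{GST,PSS}.

The momentum and the kinetic energy are conserved, and $(v'-v'_*,b')$ is obtained from $(v-v_*,b)$ by a rotation in their plane. The angle $\vartheta$ of this rotation is a continuous function of $|v-v_*|$ and $|b|$. It equals $\pi$ at $b=0$ and tends to $0$ as $|b|\to1$. The map $(b,v,v_*)\mapsto(b',v',v'_*)$ is a homeomorphism, which preserves the measure $|v-v_*|\dd b\,\dd v\,\dd v_*$ by Liouville's theorem. On compact sets of parameters, the collision lasts a bounded time and the distance between the particles is bounded below.

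\begin{lemma}\label{maxw}
Let $f\geq0$ satisfy $\int(1+|v|^2)f\,\dd v<\infty$. If $f(v)f(v_*)\leq f(v')f(v'_*)$ for a.e. $(b,v,v_*)$, then $f$ is a Maxwellian, possibly zero.
\end{lemma}

\begin{proof}
For a.e. $(\bar v,r)$, the function $\gamma(\sigma)=f(\bar v+r\sigma)f(\bar v-r\sigma)$ belongs to $L^1(\mathbb{S}^2)$. Averaging the assumption over $b$ gives $\gamma\leq\mathsf A\gamma$, where $\mathsf A$ is a Markov operator on the sphere that commutes with rotations. Both sides have the same integral, so $\gamma=\mathsf A\gamma$. On spherical harmonics of degree $l\geq1$, $\mathsf A$ acts as the average over $b$ of the Legendre polynomial $P_l(\cos\vartheta)$. This average is less than $1$, because $\vartheta\in(0,\pi)$ for a set of $b$ of positive measure. Hence $\gamma$ is constant.

Thus $f(v)f(v_*)$ depends only on $v+v_*$ and $|v|^2+|v_*|^2$. By Boltzmann's theorem, a nonnegative function with finite mass and energy that has this property is a Maxwellian, see \cite[Chapter 3]{CIP} or \cite{Villani}.
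\end{proof}

\section{Free flights}\label{sec:free}

In this section and the next one, we assume \eqref{init} and we measure lengths and times in units of $\kn$. We take $\tm$ uniform in $[2\kn,T]$, which does not change the limit points of $\pi^N$. For $s\in[-2,0]$, we now write
$$
Z^i_s=(X^i_s,V^i_s)\quad\text{for}\quad\big((X^i_{\tm+\kn s}-\yy)/\kn,\;V^i_{\tm+\kn s}\big).
$$
Thus $\pi^N=\phi^2\sum_i\delta_{Z^i_0}$. The process $\bZ_s=(Z^i_s)_{i\leq N}$ solves \eqref{sde} on the torus of side $1/\kn$, with $\e$ replaced by $\phi$ and $\lambda$ replaced by
$$
\nu=\lambda\kn=o(\phi^4).
$$
The mean number of particles per unit volume is $\phi^{-2}$. The law $G_s$ of $\bZ_s$ is symmetric and invariant under common translations of the positions. By \eqref{bounds} and convexity,
\begin{equation}\label{basic}
\sup_{s\in[-2,0]}\big(\E[|V^1_s|^2]+I(G_s)\big)\leq C,
\end{equation}
and Lemma \ref{static}(b) applies to each $G_s$ after rescaling. Let $\tau^i_\zeta$ be the shift of the state of particle $i$ by $\zeta\in\R^6$. By the Cauchy--Schwarz inequality,
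\begin{equation}\label{vshift}
\|\tau^1_{(0,a)}G_s-G_s\|_{L^1}\leq|a|\,I(G_s)^{1/2}\leq C|a|\qquad\text{for all }a\in\R^3 .
\end{equation}

We fix some vocabulary, relative to a time interval $[s_0,s_1]\subset[-2,0]$. A particle is \emph{free} if no other particle comes within distance $\phi$ of it. The \emph{system without $i$}, or without $i$ and $j$, is the solution of \eqref{sde} for the other particles, with the same states at time $s_0$ and the same Brownian motions. It does not depend on the removed particles, and it coincides with the true system as long as these are free. Finally, we set
$$
\cN_i=\Big\{\sup_{s_0\leq s\leq s_1}\sqrt{2\nu}\,|B^i_s-B^i_{s_0}|\leq\nu^{1/4}\phi\Big\}.
$$
We have $\PP(\cN_i)\to1$ and $\nu^{1/4}\phi=o(\phi^2)$. On $\cN_i$, a free particle with bounded initial speed stays within $o(\phi^2)$ of its straight motion in phase space.

We will detect encounters through the following inequality, valid for any Lipschitz path $y$:
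\begin{equation}\label{cross}
\one\Big\{\min_{[a,a']}|y|\leq2\phi\Big\}\leq\one\{|y(a)|\leq3\phi\}+\frac1\phi\int_a^{a'}|\dot y(r)|\,\one\{|y(r)|\leq3\phi\}\,\dd r .
\end{equation}

\begin{lemma}\label{free}
There is a function $\omega$ with $\omega(0+)=0$ such that for every interval $[s_0,s_0+\eta]\subset[-2,0]$,
$$
\limsup\PP(\text{particle $1$ is not free on }[s_0,s_0+\eta])\leq\omega(\eta).
$$
\end{lemma}

\begin{proof}
We shift time so that $s_0=0$. Let $d^i_s=\min_{k\neq i}|X^k_s-X^i_s|$ and $\sigma_1=\inf\{s\geq0:d^1_s\leq\phi\}$.

\smallskip
{\it Step 1.} We show that $\PP(\sigma_1\leq A\phi)\to0$ for each fixed $A$. We have $|\dot d^1_s|\leq|V^1_s|+|V^k_s|$, where $k$ is the nearest neighbor of particle $1$. A point is the nearest neighbor of at most $12$ others. So by exchangeability,
$$
\E\big[|\dot d^1_s|\one\{d^1_s\leq2\phi\}\big]\leq13\,\E\big[|V^1_s|\one\{d^1_s\leq2\phi\}\big]\leq C\,\PP(d^1_s\leq2\phi)^{1/2}.
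$$
This tends to $0$ uniformly in $s$, by Lemma \ref{static}(b). We conclude by writing
$$
\one\{\sigma_1\leq A\phi\}\leq\one\{d^1_0\leq2\phi\}+\frac1\phi\int_0^{A\phi}|\dot d^1_s|\one\{d^1_s\leq2\phi\}\dd s .
$$

{\it Step 2.} Fix $K\geq4$. Let $E$ be the event that $\cN_1$ holds, $|V^1_0|\leq K$, and particle $1$ is $K$-sparse at time $0$. We show that for $\phi$ small and all $t\in[\phi,\eta/2]$,
\begin{equation}\label{dyadic}
\PP(E,\ t<\sigma_1\leq2t)\leq C_K\varsigma,\qquad\text{where}\quad\varsigma=(\phi^2t^{-2}+t)^{1/5}.
\end{equation}
Let $(\tilde X^k,\tilde V^k)_{k\neq1}$ be the system without particle $1$. Set
$$
\tilde R(s)=\int_{t/2}^s\sum_{k\neq1}(1+|\tilde V^k_r|)\,\one\{|\tilde X^k_r-X^1_0|\leq5Kt\}\,\dd r ,
$$
and define $R(s)$ in the same way with the true system. Let $\sigma$ be the minimum of $2t$ and of the first time at which $\tilde R$ reaches $\varsigma^4t^3\phi^{-2}$. Let $G(v)$ be the indicator of the event
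$$
|v|\leq K\quad\text{and}\quad|\tilde X^k_r-X^1_0-rv|\leq2\phi\ \text{ for some $k\neq1$ and some }r\in[t,\sigma].
$$
The random function $G$ does not depend on $V^1_0$. We apply \eqref{cross} on $[a,\sigma]$ and average over $a\in[t/2,t]$. Since $t\geq\phi$, this gives
$$
G(v)\leq\frac{CK}\phi\one\{|v|\leq K\}\int_{t/2}^\sigma\sum_{k\neq1}(1+|\tilde V^k_r|)\,\one\{|\tilde X^k_r-X^1_0-rv|\leq3\phi\}\,\dd r .
$$
Hence $\int G(v)\dd v\leq CK\phi^2t^{-3}\tilde R(\sigma)\leq CK\varsigma^4$. The Brownian increments are independent of $\bZ_0$, so we may use \eqref{vshift} with $a$ uniform in the ball of radius $\varsigma$. We find
$$
\E[G(V^1_0)]\leq C\varsigma+C\varsigma^{-3}\,\E\int G(v)\dd v\leq C_K\varsigma .
$$

Suppose now that $E$ holds, that $t<\sigma_1\leq2t$ and that $G(V^1_0)=0$. Up to time $\sigma_1$, the two systems coincide and $X^1_r$ is within $\phi$ of $X^1_0+rV^1_0$. Therefore $\sigma<\sigma_1$, and so $R(2t)\geq\varsigma^4t^3\phi^{-2}$. On the other hand, exchanging the labels $1$ and $k$,
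\begin{align*}
\E[\one_ER(2t)]&\leq\int_{t/2}^{2t}\E\Big[(1+|V^1_r|)\,\#\{i\text{ $K$-sparse at time }0:|X^i_0-X^1_r|\leq5Kt\}\Big]\dd r\\
&\leq C_Kt(1+\phi^{-2}t^3).
\end{align*}
By Markov's inequality, this case has probability at most $C_K\varsigma^{-4}(\phi^2t^{-2}+t)=C_K\varsigma$. We have proved \eqref{dyadic}.

\smallskip
{\it Step 3.} Let $A\geq1$. We sum \eqref{dyadic} over the values $t=2^{-n}\eta\geq A\phi$ with $n\geq1$, and we use Step 1 on $[0,2A\phi]$. With Lemma \ref{static}(b) and \eqref{basic}, we obtain
$$
\limsup\PP(\sigma_1\leq\eta)\leq\frac C{\log K}+C_K(A^{-2/5}+\eta^{1/5}).
$$
It remains to let $A\to\infty$ and to take the infimum over $K$.
\end{proof}

We can now shift positions as well as velocities.

\begin{prop}\label{shift}
There is a function $\omega_1$ with $\omega_1(0+)=0$ such that for all $s\in[-1,0]$ and $\ell\in(0,1]$,
$$
\limsup\,\sup_{|\zeta|\leq\ell}\|\tau^1_\zeta G_s-G_s\|_{L^1}\leq\omega_1(\ell).
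$$
Consequently, let $Q\subset\R^3$ be bounded. For each $i$, let $A_i$ be a measurable function of $\bZ_s$ and of the Brownian increments after time $s$, such that $|A_i|\leq\one\{X^i_s\in Q\}$. Then, uniformly in $|\zeta|\leq\ell$ and in the $A_i$,
\begin{equation}\label{mecke}
\Big|\phi^2\sum_i\E\big[A_i(\tau^i_\zeta\bZ_s)-A_i(\bZ_s)\big]\Big|\leq|Q|\,\omega_1(\ell)+o(1).
\end{equation}
\end{prop}

\begin{proof}
Let $\eta=\sqrt\ell$. Let $\mathsf P$ be the transition kernel, over a time $\eta$, of the following dynamics. Particle $1$ solves $\dd X^1=V^1\dd s$, $\dd V^1=\sqrt{2\nu}\,\dd B^1$, and the others follow the system without particle $1$. We claim that
\begin{equation}\label{ghost}
\|G_{s-\eta}\mathsf P-G_s\|_{L^1}\leq2\omega(\eta)+o(1).
\end{equation}
Indeed, if we add the drag $-\kappa\nu|V^1|^2V^1$ to this dynamics, it coincides with the true one whenever particle $1$ is free, and Lemma \ref{free} applies. By Girsanov's theorem, removing this drag up to the time at which $|V^1|$ reaches $K$ has an entropy cost at most $C\nu K^6\to0$. That time comes before $s$ with probability at most $CK^{-2}+o(1)$, and $K$ is arbitrary. This proves \eqref{ghost}.

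Let $\zeta=(x,a)$ with $|\zeta|\leq\ell$, and set $a'=x/\eta$. Under $\mathsf P$, shifting the initial state of particle $1$ by $(0,a')$ shifts its final state by $(x,a')$ and changes nothing else. So by \eqref{vshift} and \eqref{ghost},
$$
\|\tau^1_{(x,a')}G_s-G_s\|_{L^1}\leq C|a'|+4\omega(\eta)+o(1).
$$
A further shift by $(0,a-a')$ costs at most $C\sqrt\ell$. We may thus take $\omega_1(\ell)=C\sqrt\ell+4\omega(\sqrt\ell)$.

Finally, the measure $|\tau^i_\zeta G_s-G_s|$ is invariant under common translations. The set $\{x_i\in Q\}$ therefore carries the fraction $\kn^3|Q|$ of its mass. Since $\phi^2N\kn^3=1$, \eqref{mecke} follows.
\end{proof}

\section{From the particle system to local equilibrium}\label{sec:loc}

We describe a pair of states $z,z_*\in\R^6$ with different velocities by the coordinates $\cc=\cc(z,z_*)=(s,x,b,v,v_*)$, where $b\perp v-v_*$ and
$$
z=(x+sv+\phi b,\,v),\qquad z_*=(x+sv_*,\,v_*).
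$$
If these are the states at time $0$, the two straight motions are closest at time $-s$, near the point $x$, with impact vector $\phi b$. We have
\begin{equation}\label{jac}
\dd z\,\dd z_*=\phi^2\,\mm(\dd\cc),\qquad\text{where}\quad\mm(\dd\cc)=|v-v_*|\,\dd s\,\dd x\,\dd b\,\dd v\,\dd v_* .
\end{equation}
For $K\geq1$ and $\eta\in(0,1]$, we consider the open set
$$
\cD=\{0<s<\eta,\ x\in\square,\ |b|<1,\ v\neq v_*,\ |v|^2+|v_*|^2<K^2\},
$$
which satisfies $\mm(\cD)\leq C_K\eta$. The map $\cc\mapsto\cc'=(s,x,b',v',v'_*)$ is a homeomorphism of $\cD$ that preserves $\mm$. For functions $g,g_*$ on $\R^6$, we write $g_K=\min(g,K)$ and
$$
(g\odot g_*)(\cc)=g(x+sv,v)\,g_*(x+sv_*,v_*).
$$

\begin{prop}\label{key}
Let $f$ be the density of a limit point of $\pi^N$. For each $K\geq1$ there is $C_K$ such that for all $\eta\in(0,1]$,
$$
\E\int_\cD\big[(f_K\odot f_K)(\cc)-(f\odot f)(\cc')\big]_+\,\mm(\dd\cc)\leq C_K\,\eta\,(\eta+\omega(\eta)).
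$$
\end{prop}

\begin{proof}
We work along a subsequence for which $\pi^N$ converges, and on the time interval $[-\eta,0]$. We let $\cQ\subset\R^6$ be a large ball, depending only on $K$, that contains all the states met below.

\smallskip
{\it Step 1: an observable.} Take $\psi_1,\dots,\psi_m\in C_c(\R^6)$ and $\Xi_0\in C_c(\R^m\times\cD)$ with values in $[0,1]$. Set
$$
\Xi(\pi,\cc)=\Xi_0(\langle\pi,\psi_1\rangle,\dots,\langle\pi,\psi_m\rangle,\cc),
$$
extended by $0$ for $\cc\notin\cD$. Moving or removing two particles changes $\Xi(\pi^N,\cdot)$ by $o(1)$, uniformly. We will bound from above and from below the mean of
$$
\cX=\phi^2\sum_i\Theta^i,\qquad\text{where}\quad\Theta^i=\max_{j\neq i}\Xi\big(\pi^N,\cc(Z^i_0,Z^j_0)\big).
$$
This is a weighted count of the pairs that seem to have just collided. Let $\varrho$ be a smooth probability density on $\R^6$ supported in the ball of radius $\ell\leq1/2$, and let $g=\varrho*\pi^N$. The terms $o(1)$ may depend on all these parameters, but the constants $C_K$ do not depend on $\Xi$, $\ell$ or $\eta$.

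\smallskip
{\it Step 2: the upper bound.} We show that for all $L>0$,
\begin{equation}\label{upper}
\limsup\E[\cX]\leq\E\int_\cD\Xi(f,\cc)\,(f_L\odot f)(\cc)\,\mm(\dd\cc)+\E\int_\cQ(f-L)_+ .
\end{equation}
We apply \eqref{mecke} at time $0$ to $A_i=\Theta^i$, and we average over $\zeta$ with the weight $\varrho$. This gives
$$
\E[\cX]\leq\E\int g(z)\max_j\Xi\big(\pi^N,\cc(z,Z^j_0)\big)\dd z+C_K\omega_1(\ell)+o(1).
$$
We write $g=g_L+(g-L)_+$. We bound the maximum by the sum over $j$ in the first part, and by $\one_\cQ(z)$ in the second part. By \eqref{jac}, the first part is then at most
$$
\int\pi^N(\dd x_*,\dd v_*)\int g_L(x+sv+\phi b,v)\,\Xi(\pi^N,\cc)\,|v-v_*|\,\dd s\,\dd b\,\dd v ,
$$
where $x=x_*-sv_*$. This expression and $\int_\cQ(g-L)_+$ are continuous functions of $(\pi^N,\phi)$. They are uniformly integrable by Lemma \ref{lsc}. We pass to the limit, in which $g$ becomes $\varrho*f$, and then we let $\ell\to0$. We get \eqref{upper} by dominated convergence.

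\smallskip
{\it Step 3: isolated collisions.} Let $\hat Z^i=(X^i_{-\eta}+\eta V^i_{-\eta},V^i_{-\eta})$ be the state at time $0$ predicted by straight motion.

Consider $(z,z_*)$ such that $\cc'$ lies in the support of $\Xi$, where $\cc=\cc(z,z_*)$. Start two particles at time $-\eta$ from the states whose predictions are $z$ and $z_*$. Let them follow the two-body Newton equations, without noise or drag, and call $\gamma_1,\gamma_2$ their positions. For $\phi$ small, they collide once, around time $-s$, and their coordinates at time $0$ are $\cc'+o(1)$.

Now add the noise and the drag, with Brownian motions $B^i,B^j$ that satisfy $\cN_i\cap\cN_j$. Before the collision, the states change by $o(\phi^2)$. After lengths and times are divided by $\phi$, the collision lasts a bounded time and stays in a compact set where the force is smooth. By Gronwall's lemma, it multiplies the error by at most $C/\phi$. The states thus change by $o(\phi)$ on the whole interval, and the coordinates at time $0$ are still $\cc'+o(1)$. All this is uniform in $\cc$.

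We say that $\cc$ is \emph{clear} for a family of trajectories if all of them stay at distance more than $2\phi$ from $\gamma_1$ and $\gamma_2$ during $[-\eta,0]$. Let $\pi^{ij}$ be the empirical measure at time $0$ of the system without $i$ and $j$. Set
$$
A_{ij}(z,z_*)=\Xi(\pi^{ij},\cc')\,\one\{\cc\text{ is clear for the system without $i$ and $j$}\}\,\one_{\cN_i\cap\cN_j}.
$$
This random function depends neither on $Z^i_{-\eta}$ nor on $Z^j_{-\eta}$.

If $A_{ij}(\hat Z^i,\hat Z^j)>0$, then by pathwise uniqueness the true system splits into the pair $(i,j)$ and the system without $i$ and $j$. In that case $j$ is the only particle met by $i$, and $\Theta^i\geq A_{ij}(\hat Z^i,\hat Z^j)-o(1)$. Hence $\sum_{j\neq i}A_{ij}(\hat Z^i,\hat Z^j)\leq1$, whatever the configuration at time $-\eta$, and
$$
\E[\cX]\geq\phi^2\,\E\sum_{i\neq j}A_{ij}(\hat Z^i,\hat Z^j)-o(1).
$$

{\it Step 4: shifting the two particles.} A shift of $\hat Z^i$ of size at most $\ell$ is a shift of $Z^i_{-\eta}$ of size at most $2\ell$. We apply \eqref{mecke} at time $-\eta$ to $A_i=\sum_{j\neq i}A_{ij}(\hat Z^i,\hat Z^j)$ and obtain
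$$
\E[\cX]\geq\phi^2\,\E\sum_{i\neq j}\int\varrho(z-\hat Z^i)A_{ij}(z,\hat Z^j)\dd z-C_K\omega_1(2\ell)-o(1).
$$
Let $\hat g=\phi^2\sum_i\varrho(\cdot-\hat Z^i)$, and let $\hat g^j$ be the same sum without the term $i=j$. Let $q=\min(1,K/\hat g)$ and $q^j=\min(1,K/\hat g^j)$, so that $q\leq q^j\leq1$. The function
$$
z_*\mapsto\sum_{i:\,i\neq j}\int\varrho(z-\hat Z^i)\,q^j(z)\,A_{ij}(z,z_*)\dd z
$$
does not depend on $Z^j_{-\eta}$. By \eqref{jac}, it is bounded by $K\phi^{-2}|\{z:\cc(z,z_*)\in\cD\}|\leq C_K$. We may therefore insert the factor $q^j$ and apply \eqref{mecke} again, this time to particle $j$. Up to an error $C_K\omega_1(2\ell)+o(1)$, we find that $\E[\cX]$ is at least
\begin{equation}\label{double}
\phi^2\,\E\sum_{i\neq j}\iint\varrho(z-\hat Z^i)\varrho(z_*-\hat Z^j)\,q(z)q(z_*)\,A_{ij}(z,z_*)\,\dd z\,\dd z_* .
\end{equation}

{\it Step 5: the lower bound.} Let $\cF$ be the set of the particles $i$ that are free on $[-\eta,0]$ and satisfy $\cN_i$ and $|Z^i_0-\hat Z^i|\leq\phi$. By Lemma \ref{free}, $\PP(1\notin\cF)\leq\omega(\eta)+o(1)$. If $i,j\in\cF$, the system without $i$ and $j$ is part of the true system. In that case,
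$$
A_{ij}(z,z_*)\geq\big(\Xi(\pi^N,\cc')-o(1)\big)\,\one\{\cc\text{ is clear for the true system}\},
$$
and the right-hand side no longer depends on $i$ and $j$. We keep only these terms in \eqref{double}, and we add the terms $i=j$, whose contribution is $O(\phi^2)$. Setting $\tilde g=q\,\phi^2\sum_{i\in\cF}\varrho(\cdot-\hat Z^i)\leq K$, we see from \eqref{jac} that \eqref{double} is at least
\begin{equation}\label{tilde}
\E\int_\cD\Xi(\pi^N,\cc')\,\tilde g(z)\tilde g(z_*)\,\one\{\cc\text{ is clear for the true system}\}\,\mm(\dd\cc)-o(1).
\end{equation}

For a fixed $\cc$, the paths $\gamma_1,\gamma_2$ are deterministic and have speed at most $K$. By translation invariance and \eqref{basic}, we have $\E\sum_k(1+|V^k_r|)\one\{|X^k_r-y|\leq3\phi\}\leq C\phi$ for all $r$ and $y$. So by \eqref{cross}, $\cc$ fails to be clear with probability at most $C_K(\phi+\eta)$. Removing the indicator from \eqref{tilde} thus costs at most $C_K\eta^2+o(1)$.

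Next, $\hat g_K-\tilde g$ involves only particles outside $\cF$, and the particles of $\cF$ contribute $o(1)$ to $\hat g-g$. By translation invariance again,
$$
\E\|\tilde g-g_K\|_{L^1(\cQ)}\leq C_K\omega(\eta)+o(1).
$$
Both functions are bounded by $K$, and $s$ ranges over an interval of length $\eta$. Replacing $\tilde g$ by $g_K$ in \eqref{tilde} therefore costs at most $C_K\eta\,\omega(\eta)+o(1)$. We now pass to the limit, and then let $\ell\to0$. The result is
\begin{equation}\label{lower}
\liminf\E[\cX]\geq\E\int_\cD\Xi(f,\cc')\,(f_K\odot f_K)(\cc)\,\mm(\dd\cc)-C_K\eta(\eta+\omega(\eta)).
\end{equation}

{\it Step 6: conclusion.} We change $\cc$ into $\cc'$ in \eqref{upper} and compare with \eqref{lower}:
$$
\E\int_\cD\Xi(f,\cc')\big[(f_K\odot f_K)(\cc)-(f_L\odot f)(\cc')\big]\mm(\dd\cc)\leq C_K\eta(\eta+\omega(\eta))+\E\int_\cQ(f-L)_+ .
$$
The left-hand side is the integral of $\Xi$ against a finite signed measure. By density, the inequality holds for every measurable $\Xi$ with values in $[0,1]$. We take the indicator of the set where the bracket is positive, we use that $f_L\leq f$, and we let $L\to\infty$.
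\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Tightness and the existence of $f$ were proved in Lemma~\ref{lsc}. We divide the inequality of Proposition \ref{key} by $\eta$ and let $\eta\to0$. Its integrand is bounded by $K^2$. As $s\to0$, each of the four values of $f$ in it converges in measure to its value at $s=0$, by continuity of translations in $L^1_{loc}$. Hence a.s.,
$$
f_K(x,v)f_K(x,v_*)\leq f(x,v')f(x,v'_*)
$$
for a.e. $(x,b,v,v_*)$ with $x\in\square$ and $|v|^2+|v_*|^2<K^2$. We let $K\to\infty$ and apply Lemma \ref{maxw}. Translation invariance extends the conclusion to a.e. $x\in\R^3$.
\end{proof}

\section{Entropic propagation of chaos}\label{sec:euler}

We go back to macroscopic units. Let $M=M_{\rho,u,\theta}$ be any smooth, positive, time-dependent local Maxwellian of total mass $1$, and let $\beta=1/\theta$. We study
$$
\cH(t)=H_N(F^N_t|M_t)+\tfrac12\E[\beta(t,X^1_t)U^1_t],
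$$
in which both terms are nonnegative.

\begin{lemma}\label{yau}
For $0\leq s\leq t$,
\begin{equation}\label{relent}
\cH(t)\leq\cH(s)+\int_s^t\E\big[\Gamma(r,Z^1_r)+W^1_r\,R(r,Z^1_r)\big]\dd r,
\end{equation}
where
\begin{align*}
\Gamma&=M^{-1}\big[-\partial_tM-v\cdot\nabla_xM+\lambda\Delta_vM+\kappa\lambda\dv_v(|v|^2vM)\big],\\
R&=(\partial_t\beta)_++\|\nabla(\beta u)\|_\infty+\|\nabla\beta\|_\infty|v|+\kappa\lambda\big(3-\beta\,v\cdot(v-u)\big).
\end{align*}
\end{lemma}

\begin{proof}
We have $\cH=S(F^N)+\frac1N\E\sum_i[-\log M(Z^i)+\frac12\beta(X^i)U^i]$, and we apply the It\^o formula to the sum. Write $\beta_i,u_i$ for the values at $X^i$, and $K_{ij}$ for the force exerted by $j$ on $i$. The terms that contain forces add up to
$$
\sum_{i<j}K_{ij}\cdot\Big[\frac{\beta_i-\beta_j}2(V^i+V^j)-\beta_iu_i+\beta_ju_j\Big].
$$
Since $|K_{ij}||X^i-X^j|\leq\Psi((X^i-X^j)/\e)$, this is at most
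$$
\frac12\sum_iW^i\big(\|\nabla\beta\|_\infty|V^i|+\|\nabla(\beta u)\|_\infty\big).
$$
The other terms of the drift are, for each particle, with $(x,v)=Z^i$,
$$
-(\partial_t+v\cdot\nabla_x)\log M+3\lambda\beta-\kappa\lambda(|v|^2+W^i)\beta\,v\cdot(v-u)+\tfrac12U^i(\partial_t+v\cdot\nabla_x)\beta .
$$
For the entropy we use \eqref{diss}. Expanding $\int F|\nabla_{v_1}\log F+\beta(v_1-u)|^2\geq0$ gives
$$
-I(F)\leq\E_F\big[\beta^2|V^1-u|^2-6\beta\big].
$$
We add these contributions, and we use that $U^i\leq W^i$, that $\Delta_vM/M=\beta^2|v-u|^2-3\beta$, and that $\dv_v(|v|^2vM)/M=5|v|^2-\beta|v|^2v\cdot(v-u)$.
\end{proof}

We collect three more facts. Under \eqref{init}, Lemma \ref{static} and \eqref{bounds} show that, uniformly on bounded time intervals,
\begin{equation}\label{Wsmall}
\E[W^1_t]\leq C\|\theta\|_\infty\cH(t)+o(1).
\end{equation}
Next, by \eqref{entin}, any two positive probability densities $M,M'$ satisfy
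\begin{equation}\label{renyi}
H_N(F|M')\leq2H_N(F|M)+\log\int M^2/M' .
\end{equation}
The last term is $O(a^2)$ if $M$ and $M'$ are local Maxwellians whose parameters differ by $O(a)$. Finally, for $m=M_{\rho',u',\theta'}$,
\begin{equation}\label{hmax}
h(m|M)=\rho'\log\frac{\rho'}\rho-\rho'+\rho+\rho'\Big[\frac{|u'-u|^2}{2\theta}+\frac32\Big(\frac{\theta'}\theta-1-\log\frac{\theta'}\theta\Big)\Big].
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:comp}]
We fix $\lambda$ small and use Lemma \ref{yau} with $M=M^\lambda$. The constants may depend on $\lambda$ until the last line. The assumption implies \eqref{init} and $\cH(0)\to0$, and $\cH$ is bounded by \eqref{bounds}.

\smallskip
{\it Step 1.} The function $\Gamma$ is a polynomial in $v$ with leading term $-\lambda\beta|v|^4$, and $R$ contains the term $-\lambda\beta|v|^2$. So both are bounded above. We claim that for all $(t,x)$ and every Maxwellian $m=M_{\rho',u',\theta'}$,
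\begin{equation}\label{quad}
\int_{\R^3}\Gamma(t,x,v)\,m(v)\,\dd v\leq C\,h\big(m\,|\,M_t(x,\cdot)\big).
\end{equation}
By \eqref{moments}, the left-hand side and its gradient in $(\rho',u',\theta')$ vanish at the point $(\rho,u,\theta)$. By \eqref{hmax}, inequality \eqref{quad} thus holds in a neighborhood of that point. Outside this neighborhood, the left-hand side is at most $C\rho'$, while $h(m|M)\geq c\rho'$ by \eqref{hmax}. The constants are uniform in $(t,x)$ by compactness.

\smallskip
{\it Step 2.} Let $\bar\cH(t)=\limsup\cH(t)$. Fix $t\in(0,T]$, and define $\pi^N$ with $\tm$ uniform in $[0,t]$. Take a subsequence along which $\cH(t)\to\bar\cH(t)$ and $(\tm,\yy,\pi^N)$ converges in law, and let $f$ be the limit density. We have
$$
\int_0^t\E[\Gamma(r,Z^1_r)]\dd r=t\,\E\int_{\square\times\R^3}\Gamma(\tm,\yy+\kn x,v)\,\pi^N(\dd x,\dd v).
$$
The mean mass of $\square\times\R^3$ is $1$ for both $\pi^N$ and $f$. Fatou's lemma, applied to $C-\Gamma\geq0$, therefore bounds the $\limsup$ of this quantity by
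$$
t\,\E\int_{\square\times\R^3}\Gamma(\tm,\yy,v)f(x,v)\dd x\dd v\leq Ct\,\E\int_\square h\big(f(x,\cdot)|M_\tm(\yy,\cdot)\big)\dd x\leq C\int_0^t\bar\cH(r)\dd r .
$$
Here we used Theorem \ref{th:loc} and \eqref{quad}, and then \eqref{eq:lsc}. With \eqref{relent} and \eqref{Wsmall}, we arrive at $\bar\cH(t)\leq C\int_0^t\bar\cH(r)\dd r$. Hence $\bar\cH=0$.

\smallskip
{\it Step 3.} By \eqref{relent} and \eqref{bounds}, $\cH(t)\leq\cH(s)+C(t-s)$ for $s\leq t$. The convergence of $\cH$ to $0$ is therefore uniform on $[0,T]$, which is the first claim. The second one follows from \eqref{renyi}, since the parameters of $M^\lambda$ and of the Euler solution differ by $O(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:incomp}]
Here the constants do not depend on $\lambda$ or $\delta$. For $t\leq T/\delta$, we use Lemma \ref{yau} with
$$
\theta=1+2\lambda t,\qquad u=\delta w(\delta t,x),\qquad\rho=c(t)\exp\big(\delta^2P(\delta t,x)/\theta\big),
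$$
where $c(t)$ is such that $\int_\T\rho=1$. Note that $\theta\in[1,1+2T]$ and $\rho=1+O(\delta^2)$. By \eqref{renyi}, $\limsup\cH(0)\leq C\delta^4$.

Let $D=\partial_t+u\cdot\nabla_x$. We have $Du+\theta\nabla\log\rho=0$ and $\theta'=2\lambda$. A direct computation then gives
$$
\Gamma=-D\log\rho-\beta\,\nabla u:(v-u)\otimes(v-u),\qquad R\leq C\delta .
$$
Moreover $|D\log\rho|\leq C\delta^3$, and $\int_\T\rho\,D\log\rho\,\dd x=0$ because $\dv u=0$. Using $\dv u=0$ again and \eqref{hmax}, we find that for every Maxwellian $m=M_{\rho',u',\theta'}$,
\begin{align*}
\int_{\R^3}\Gamma m\,\dd v&\leq-\rho\,D\log\rho+C\delta^3|\rho'-\rho|+C\delta\rho'|u'-u|^2\\
&\leq-\rho\,D\log\rho+C\delta\,h(m|M)+C\delta^5 .
\end{align*}
Large velocities are controlled by \eqref{entin}. Since $|\Gamma|\leq C\delta(1+|v|^2)$, we have for all $K\geq1$
$$
\E\big[|\Gamma(t,Z^1_t)|\one\{|V^1_t|\geq K\}\big]\leq C\delta\big(\cH(t)+e^{-cK^2}\big).
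$$

We now argue as in Step 2 of the previous proof. We cut $\Gamma$ off continuously between $|v|=K$ and $|v|=K+1$, we pass to the limit using Lemma \ref{lsc}, and we let $K\to\infty$. The term $\rho\,D\log\rho$ disappears after averaging over $\yy$. With Theorem \ref{th:loc}, \eqref{eq:lsc} and \eqref{Wsmall}, we obtain
$$
\bar\cH(t)\leq C\delta^4+C\delta\int_0^t\bar\cH(r)\dd r+C\delta^5t .
$$
Hence $\bar\cH\leq C\delta^4$ on $[0,T/\delta]$. The bound is uniform in time as in Step 3 above, and \eqref{renyi} allows us to replace $\rho$ by $1$.
\end{proof}

\end{document}
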